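\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\E{\mathbb E}
\newcommand\ep{\varepsilon}
\newcommand\la{\lambda}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}
\DeclareMathOperator\tr{tr}
\theoremstyle{definition}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{df}[prop]{Definition}
\newtheorem{problem}[prop]{Problem}

\title{Gaussian efficiency for positive quadrature rules on spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A quadrature rule on the sphere $S^d$ has $d+1$ parameters per node, so one hopes to match $D$ moments with about $D/(d+1)$ nodes, as Gauss did for $d=1$. We show that in every dimension, a generic continuous density attains this count up to an additive constant in infinitely many degrees. When $d$ is a large multiple of $16$, we show that every positive continuous density attains it up to a factor $1+o(1)$ as the degree grows. The second proof rests on the gaps between the norms in an even unimodular lattice.
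\end{abstract}
\maketitle

\section{Introduction}

On the real line, a Gaussian rule with $N$ nodes matches $2N$ moments, one for each of its parameters. Its nodes, and those of the minimal rules of even degree, are generalized eigenvalues of moment matrices \cite{bkrsv}. In several variables there is no such construction, and even the number of nodes needed is unknown. In this paper we ask whether a rule with positive weights can still match one moment per parameter.

Write $\Pi_n$ for the space of real polynomials of degree at most $n$ on $S^d$, and $D_n$ for its dimension.

\begin{df}
A \textbf{density} is a strictly positive continuous function $\rho$ on $S^d$. A \textbf{quadrature rule} of degree $n$ for $\rho$ consists of nodes $y_j\in S^d$ and weights $w_j>0$ such that
\[\int f\rho\ =\ \sum_j w_jf(y_j)\qquad\text{for all }f\in\Pi_n.\]
We denote the least number of nodes of such a rule by $N_\rho(n)$. A property holds for \textbf{generic} $\rho$ if it holds on a comeagre set of densities in the uniform norm.
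\end{df}

Tchakaloff's theorem gives $N_\rho(n)\le D_n$, and the classical lower bound is $D_{\lfloor n/2\rfloor}\sim2^{-d}D_n$. The ratio $D_n/((d+1)N)$ is the \emph{efficiency} of a rule with $N$ nodes. McLaren \cite{mcl} introduced it on $S^2$, and efficiency one is the usual target of numerical constructions \cite{xg}. The recent survey \cite{pot} stresses how little is known about it for $d>1$. Product rules have limiting efficiency $2^d/(d+1)!$. The results of \cite{brv,eeggp} give the correct order $n^d$, with unspecified constants. For arbitrary measures, Riener and Schweighofer \cite{rs} improved Tchakaloff's bound in the plane. On the other hand, di Dio and Kummer \cite{dk} showed that in high dimension some measures need nearly one node per moment, so an assumption on the measure is necessary.

\begin{thm}\label{thm:main}
Let $d\ge2$.
\begin{itemize}
\item[(a)] For generic $\rho$, we have $N_\rho(n)\ge D_n/(d+1)$ for all $n$, and
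\[N_\rho(n)\ \le\ \frac{D_n}{d+1}+d\qquad\text{for infinitely many }n.\]
\item[(b)] There is a $d_0$ such that if $d\ge d_0$ is divisible by $16$, then for every $\rho$,
\[N_\rho(n)\ \le\ \Big(\frac1{d+1}+o(1)\Big)D_n\qquad\text{as }n\to\infty.\]
\end{itemize}
In particular, $N_\rho(n)\sim D_n/(d+1)$ for generic $\rho$ in the dimensions of (b).
\end{thm}

Part (b) includes the uniform measure. We do not compute $d_0$, and we do not obtain (b) in the other dimensions.

In Section~\ref{sec:sphere} we prove (a) and reduce (b) to finding rules on flat tori at which the moment equations have full rank. Such a rule can have fewer parameters than the volume of its frequency ball, because the norms in an integral lattice have gaps. We spend this margin a little at a time along a chain of lattices. Sections~\ref{sec:torus} and~\ref{sec:count} supply the algebra and the lattice point counts. Section~\ref{sec:first} constructs the first rule, and Section~\ref{sec:refine} refines it. Open cases are discussed in Section~\ref{sec:other}.

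Several ingredients are borrowed. Norm gaps give dense packings in the work of Conway and Thompson \cite[Ch.~II]{mh} and of Venkatesh \cite{ven}. Degenerations to monomials are standard for secant varieties \cite{dra,lmr}. Averaging over sublattices of prime index goes back to Rogers \cite{rog}.

\section{From Periodic Rules to the Sphere}\label{sec:sphere}

In this section we prove Theorem~\ref{thm:main}(a), and constants may depend on $d$ and $\rho$. Let $\mu$ be a periodic positive measure on $\R^d$ with finitely many atoms per cell. Consider Schwartz functions $h$ whose spectrum, in angular frequency, lies in the ball of radius $r$. We call $\mu$ \textbf{exact up to $r$} if $\int h\,d\mu=\int h\,dx$ for all such $h$. It is \textbf{regular up to $r$} if, in addition, only $h=0$ vanishes together with its gradient on $\supp\mu$. Put $\beta_d=\vol(B^d)/((2\pi)^d(d+1))$, so that $D_n/(d+1)\sim\beta_d\vol(S^d)n^d$.

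\begin{prop}\label{prop:transfer}
Let $0<\ep<1/2$, and let $\mu$ be exact up to $1+2\ep$ with $\beta$ atoms per unit volume. For large $n$ there are at most $(1+6\ep)\beta\vol(S^d)n^d$ nodes $y_j$ and weights $w_j>0$ with
\[\Big|\sum w_jf(y_j)-\int f\rho\Big|\ \le\ o(1)\|f\|_1\qquad\text{uniformly for }f\in\Pi_n.\]
If $\mu$ is regular up to $1+2\ep$, then the error can be made zero.
\end{prop}

\begin{proof}
Choose finitely many charts $\psi$ with $\|D\psi\|\le1+\ep$ and Jacobian at least $1-\ep$. Choose a subordinate partition of unity whose supports have total volume at most $(1+\ep)\vol(S^d)$. For a chart with cutoff $\chi$, let $q$ be $(\chi\rho)\circ\psi$ times the Jacobian. For each atom $x$ with $q(x/n)>0$, take the node $\psi(x/n)$ with weight $n^{-d}\mu(\{x\})q(x/n)$. The number of nodes is as claimed.

For $f\in\Pi_n$ let $F(y)=\max_z|f(z)|(1+n\dist(y,z))^{-d-1}$. Then $\|F\|_1\le C\|f\|_1$, and $|\nabla^jf|\le Cn^jF$ for $j\le3$; see \cite[\S\S2.6, 5.2]{dx}. In a chart put $g(x)=f(\psi(x/n))$ and $G(x)=F(\psi(x/n))$. As $n\to\infty$, any sequence of functions $g(y+\cdot)/G(y)$ with $y/n\in\supp q$ has a subsequence converging locally in $C^1$. The limit has polynomial growth. Its spectrum lies in the ball of radius $1+\ep$, since $f$ is a trigonometric polynomial of degree $n$ on each great circle.

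Fix a Schwartz function $\varphi$ of integral one with spectrum in the ball of radius $\ep$, and let $\delta>0$. Apply the hypothesis on $\mu$ to $\varphi$ times a limit function. By compactness there are a compactly supported approximation $\tilde\varphi$ of $\varphi$, of integral one, and a constant $B$ such that for large $n$ and all $f$ and $y$,
\begin{gather*}
\Big|\int\tilde\varphi(x-y)g(x)\,(d\mu-dx)\Big|\ \le\ \delta G(y),\\
|g(y)|\ \le\ B\sum_{x\in\supp\mu,\ |x-y|\le B}\big(|g(x)|+|\nabla g(x)|\big)+\delta G(y),
\end{gather*}
the second in the regular case only. Integrate against $n^{-d}q(y/n)\,dy$ and sum over the charts. Since $q$ is uniformly continuous, the first inequality gives the error bound. The second, with $\delta$ small, gives
\[\sum w_j\big(|f(y_j)|+|\nabla f(y_j)|/n\big)\ \ge\ c\|f\|_1.\]

Now map $(\alpha,u)$, in the supremum norm, to the functional $f\mapsto\sum w_j(1+\alpha_j)f(\exp_{y_j}(u_j/n))$ in the dual of $(\Pi_n,\|\cdot\|_1)$. By duality, the derivative at zero maps the unit ball onto a set containing a ball of radius $c$. The derivative is Lipschitz, uniformly in $n$, because $\sum w_jF(y_j)\le C\|f\|_1$. Newton iteration therefore removes the error with $(\alpha,u)=o(1)$.
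\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Rules with fewer than $D_n/(d+1)$ nodes represent a $\sigma$-compact null set in $\Pi_n^*$. The moment map is continuous and open, so the preimage of this set is meagre. This proves the lower bound.

Next we show that the values and gradients at $\lfloor D_n/(d+1)\rfloor+d$ general points span $\Pi_n^*$. The argument is that of Blomenhofer and Casarotti \cite{bc}. The complexification of $\Pi_n$ is an irreducible module for $SO(d+2,\C)$, and evaluations lie on the cone over the invariant quadric. Let $T_y$ be the span of the value and gradient at $y$. For general points put $K_m(y)=(T_{y_1}+\dots+T_{y_m})\cap T_y$. If $0<\dim K_m=\dim K_{m+1}$, we may replace the $y_i$ one at a time without changing $K_m(y)$. The spaces $K_m(y)$ then span a nonzero submodule inside $\sum T_{y_i}$, so this sum is everything. Thus, once $\dim K_m$ is positive, it increases strictly until the sum is everything. It is first positive for some $m\le D_n/(d+1)$ and never exceeds $d+1$, which gives the claim.

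By a theorem of Ball \cite{ball}, there is a lattice packing of density at least $2(d-1)\zeta(d)2^{-d}>(d+1)2^{-d}$. By Poisson summation, the suitably scaled dual lattice carries a measure that is exact up to $1+2\ep$ and has $(1+6\ep)\beta<\beta_d$, for some $\ep>0$. Fix $\rho$ and $\delta>0$. For large $n$, Proposition~\ref{prop:transfer} gives fewer than $D_n/(d+1)$ nodes with error at most $\delta\|f\|_1$. Add nodes of tiny weight until there are $\lfloor D_n/(d+1)\rfloor+d$ of them, and move all nodes slightly into general position. The error is now at most $2\delta\|f\|_1$.

By the Hahn--Banach theorem the error is $\int fg$ with $|g|\le2\delta$. After mollifying $g$ and adding a small polynomial, we may take $g$ continuous with $|g|\le3\delta$. We now have an exact rule for $\rho+g$ at which the moment equations have full rank. By the implicit function theorem, every density near $\rho+g$ has a rule of the same degree and size. So for each $m$, the upper bound holds for some $n\ge m$ on a dense open set of densities.
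\end{proof}

\section{Regular Rules on a Torus}\label{sec:torus}

Write $e(u)=e^{2\pi iu}$. Let $\Gamma\subset\R^d$ be a lattice and $S$ a finite subset of a coset of $\Gamma$. The \textbf{jet matrix} on $S$ of a list $X$ of points in $\R^d/\Gamma^*$ has, for each $x\in X$, the $d+1$ rows $(1,\la)e(\la\cdot x)$, with columns indexed by $\la\in S$. The dimension of its left kernel is the \textbf{waste} of $X$ on $S$, and that of its right kernel is the \textbf{corank}. We call $X$ \textbf{independent} on $S$ if the waste is zero. Neither number increases under small perturbations of $X$. Let $h(S)$ be the largest number of points of $S$ in an affine hyperplane.

Let $0\in S_0=-S_0\subset\Gamma$, and let $V$ be the space of real trigonometric polynomials with spectrum in $S_0$. Write $\phi(x)\in V^*$ for evaluation at $x$. A \textbf{rule} for $S_0$ is a list $X$ with positive weights such that $\sum w_x\phi(x)$ is the mean value functional. It is \textbf{regular} if its corank on $S_0$ is zero, that is, if $\sum w_x\phi(x)$ is a submersion in the nodes and weights at this point.

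If $\Gamma\subset\Gamma'$, then $X$ lifts to $[\Gamma':\Gamma]\,|X|$ points of $\R^d/\Gamma'^*$. After a finite Fourier transform, the jet matrix of the lift is block diagonal, with the jet matrix of $X$ on each coset of $\Gamma$ as a block. A rule for $S_0'\cap\Gamma$ lifts to a rule for $S_0'$.

\begin{lem}\label{lem:greedy}
Order $S$ by a linear form that separates its points. Let $E_0$ be $S$ minus the first basis among the columns of the jet matrix of $X$. Let $E_{j+1}$ be $E_j$ minus its first maximal affinely independent subset. Then for a general list $Y$ of $m$ points, $X\cup Y$ has corank at most $|E_m|$ on $S$.

In particular, $Y$ adds no waste if $|S|\ge(d+1)(|X|+m)+h(S)$. Moreover, on any space of more than $h(S)$ dimensions of functions with spectrum in $S$, the value and gradient at a general point are independent.
\end{lem}

\begin{proof}
Generic ranks do not change if we allow complex points. Translating $X$ by $ir\theta$ multiplies column $\la$ by $e^{-2\pi r\theta\cdot\la}$. As $r\to\infty$, the row space tends to the coordinate subspace of the first basis. Since $Y$ is general, the corank of $X\cup Y$ is thus at most that of $Y$ on $E_0$. Repeat this for each point of $Y$. In the same way, a space of functions degenerates to one spanned by monomials, whose exponents in the last statement are not in a hyperplane.
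\end{proof}

\begin{lem}\label{lem:complete}
Let $X$ be a rule for $S_0$ of corank $\delta$, and let $m\ge2\delta$. For all $Y$ in a nonempty open set of $m$-tuples, there are regular rules $X'\cup Y$ with $X'$ arbitrarily close to $X$. If $\delta=0$, every $Y$ will do.
\end{lem}

\begin{proof}
Let $W\subset V$ be the space of functions vanishing doubly on $X$. They have mean zero, so $W$ contains no nonzero nonnegative function. By Steinitz's theorem, at most $2\delta$ vectors $\phi(y)|_W$ positively span $W^*$. This is an open condition, and it survives adding points. So there are $b_y>0$ with $\sum_Yb_y\phi(y)|_W=0$. Give $Y$ the weights $\ep b$, move the nodes and weights of $X$ by $\ep u$, and divide the moment equations by $\ep$. At $\ep=0$ we get a surjective linear system in $(u,b)$ with a solution having $b>0$. The implicit function theorem finishes the proof.
\end{proof}

The next lemma removes waste on a set that is much larger than $S_0$.

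\begin{lem}\label{lem:recycle}
Suppose that each minor of the jet matrix on $S$, as a function of one node, is either zero or vanishes everywhere to order at most $r$. Let $X$ be a regular rule for $S_0$ with waste $\omega$ on $S$, where
\[|S|\ >\ (d+1)(|X|+r\omega)+|S_0|+h(S).\]
Then some regular rule for $S_0$ with at most $|X|+r\omega$ nodes is independent on $S$.
\end{lem}

\begin{proof}
It suffices to lower a positive waste using at most $r$ new nodes. Let $\mathcal D$ and $W$ be the left and right kernels of the jet matrix on $S$. Near $X$, the rank exceeds its value at $X$ by the rank of an analytic Schur complement $\Sigma\colon\mathcal D\to W^*$. Take a node involved in a dependency. By Lemma~\ref{lem:greedy}, moving this node alone to general position raises the rank. Hence $\Sigma$ vanishes at $X$ to order at most $r$.

Since $X$ is regular, there are local coordinates $(z,v)$ on nodes and weights, where $z\in V^*$ is the error in the moments. If $\Sigma(0,v)\not\equiv0$, we are done. Otherwise replace $X$ by the rule at a general $(0,v)$. Then for some $a\in\mathcal D$, the lowest order term of $\Sigma(z,0)a$ is a nonzero form $P(z)$ of degree $m\le r$, with values in $W^*$.

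Take general points $y_1,\dots,y_m$, and let $T_i\subset W^*$ be spanned by the value and gradient at $y_i$. These spaces are independent. Adding the $y_i$ with weights $\ep w_i$ and taking $z=-\ep\sum w_i\phi(y_i)$ gives a regular rule. For small $\ep$ it has less waste, unless $P(\sum w_i\phi(y_i))\in\sum T_i$. So we may suppose that this holds for all $w$ and all general $y_i$. Then the polarization $p=P(\phi(y_1),\dots,\phi(y_m))$ lies in $\sum T_i$.

Fix $y_2,\dots,y_m$, and let $W_1\subset W$ be the annihilator of $T_2+\dots+T_m$. Define a linear map $F\colon W_1\to V\otimes\C$ by $F_f(y_1)=\langle p,f\rangle$. For general $y$ we have $F_f(y)=b(y)\cdot(f(y),\nabla f(y))$, with $b(y)$ independent of $f$. But $\dim\ker F>h(S)$, so $b(y)=0$ by Lemma~\ref{lem:greedy}. Thus $F=0$, that is, $p\in\sum_{i\ne1}T_i$. By symmetry we may omit any index, so $p=0$. As the $\phi(y)$ span $V^*$, we get $P=0$, a contradiction.
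\end{proof}

\begin{lem}\label{lem:connect}
Suppose that for each $S$ in a finite family, $|S|\ge2(d+1)m+h(S)$, and some regular rule $X_S$ for $S_0$ with at most $m$ nodes is independent on $S$. Then one regular rule with $2m$ nodes is independent on all of them.
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:greedy} and~\ref{lem:complete} we may assume $|X_S|=m$. Let $X$ be one of these rules. The regular rules with $2m$ labelled nodes form a real analytic manifold, which contains the paths $(1-a)X\cup aX_S$ for $0<a<1$. For small $a$, a small adjustment of $X$ compensates for moving the second list along any path. So all the paths lie in one component. Near $a=1$, that component likewise contains a small perturbation of $X_S$ together with $m$ general nodes, and this rule is independent on $S$. By analyticity, independence on $S$ holds on a dense open subset of the component.
\end{proof}

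\section{Lattice Points in Balls}\label{sec:count}

From now on $d$ is a large multiple of $16$. The constants $c,C>0$ are absolute, and $o(\cdot)$ refers to $d\to\infty$, uniformly in all other variables. Put $Q(x)=|x|^2/2$ and $\Theta_\Gamma(u)=\sum_{x\in\Gamma}e^{-uQ(x)}$. By Poisson summation, the same sum over a coset of $\Gamma$ is at most $\Theta_\Gamma(u)$.

By Siegel's theorem, the average theta series of even unimodular lattices of rank $d/2$ is the Eisenstein series of weight $d/4$. Its value at $i$ is bounded, and its value at $7i/2\pi$ is $1+O(e^{-cd})$. So we can choose such a lattice $B$ for which $L=B\oplus B$ satisfies
\begin{equation}\label{eq:L}
\Theta_L(7)\le1+e^{-cd},\qquad\Theta_L(u)\le C\max\{1,(2\pi/u)^{d/2}\}.
\end{equation}
In particular, the minimal length $\la_1$ of $L$ is at least $c\sqrt d$.

Let $J(u,v)=(-v,u)$ and $L_i=(1+J)^{-i}L$. Then $L_i\subset L_{i+1}$ and $L_{i+2}=\frac12L_i$. Put $k_0=\lceil d/10.8\rceil$ and
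\[S_i(\xi)\ =\ \{x\in L_i+\xi:Q(x)<k_0\}.\]
When working at \textbf{level} $i$, we apply the similarity $(1+J)^i$ and drop the index. Then $L_i$ becomes $L$, and the ball becomes $\{Q<k\}$ with $k=2^ik_0$. Put
\[t=t_i=d/2k\le5.4,\qquad R=\sqrt{d/t},\qquad m(u)=\vol\{Q<u\},\qquad M=m(k).\]
Note that $M\asymp d^{-1/2}(2\pi/t)^{d/2}e^{tk}$ and $m'(k)=tM$.

Let $A(s)=s/(e^s-1)$. Graham and Vaaler \cite{gv} showed that for every $\delta>0$, the function $g(u)=e^{tu}\mathbf 1_{u<0}$ has an integrable minorant $g_-$ and majorant $g_+$ with spectrum in $[-2\pi\delta,2\pi\delta]$ and with $t\int g_\mp=A(\pm t/\delta)$. We shall also use Poisson summation for a lattice $\Gamma$ of rank $b$, in the form
\begin{equation}\label{eq:poisson}
\sum_{x\in\Gamma+\xi}e(\eta\cdot x)e^{-sQ(x)}\ =\ \frac{(2\pi/s)^{b/2}}{\det\Gamma}\sum_{w\in\Gamma^*}e(\xi\cdot w)\,e^{-4\pi^2Q(w-\eta)/s}.
\end{equation}

\begin{lem}\label{lem:coarse}
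Let $\Gamma$ have rank $b\in\{d-1,d\}$, and suppose $\Gamma^*$ has minimal length at least $\la_1/2$. Assume that $t$ is below a small constant, or that $\Gamma=L$ and $t\le5.4$. Let $S$ be the part of a coset of $\Gamma$ in $\{Q<b/2t\}$, and $M$ the volume of this ball divided by $\det\Gamma$.
\begin{itemize}
\item[(a)] For fixed $j\ge0$, a flat of codimension $j$ contains $O((t/d)^{j/2}M)$ points of $S$. For small $t$, also $|S|\ge cM$.
\item[(b)] If $\Gamma=L$ and $t$ is bounded below, the counting measure of $S$ is dominated by a measure $\omega$ of mass $O(M)$ with $\int e^{\eta\cdot x}d\omega\le CMe^{C|\eta|^2}$. After normalization, its marginals of bounded dimension tend uniformly to $N(0,I/t)$.
\end{itemize}
\end{lem}

\begin{proof}
Put $k=b/2t$ and $\omega(x)=e^{-t(Q-k)}g_+(Q-k)$, with $2\pi\delta=t/10$. This is a superposition, with bounded density, of the functions $e^{-s(Q-k)}$ for $s=t(1+i\sigma)$ and $|\sigma|\le0.1$. For these $s$ we have $\operatorname{Re}(4\pi^2/s)>39/t$, and $39/5.4>7$. Bound the right side of \eqref{eq:poisson} by \eqref{eq:L}, or by a packing bound if $t$ is small. This gives
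\[\Big|\sum_{\Gamma+\xi}\omega(x)e(\eta\cdot x)\Big|\ \le\ CMe^{-c\dist(\eta,\Gamma^*)^2/t}.\]
To count the points in a flat, average this over $\eta$ in a $j$-dimensional subtorus of $\R^b/\Gamma^*$. For $\varrho\le\la_1/8$, the fraction of the subtorus within distance $\varrho$ of zero is $O((\varrho/\sqrt d)^j)$. This proves the upper bound in (a).

For bounded $\eta$, the terms with $w\ne0$ are exponentially small and the $\sigma$-integral concentrates at $0$. This gives the Gaussian limit in (b), and with $g_-$ in place of $g_+$ it gives the lower bound in (a). The exponential moment follows from \eqref{eq:poisson} with imaginary $\eta$, by completing the square in $w$.
\end{proof}

Fix a minimal vector $y_0$ of $L_0$ and a small constant $\kappa$. Let $C_i$ be the cap $\{y_0\cdot x>a_i\}$ of $\{Q<k_0\}$ that has relative volume $\kappa t_i$. Thus $C_{i+1}\subset C_i$.

\begin{lem}\label{lem:cap}
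There are constants $K$ and $t_*>0$, independent of $\kappa$, such that $|S(\xi)\cap C_i|\le K\kappa tM$ at every level $i$. If $t\le t_*$, then
\[|S(\xi)\cap(C_i\setminus C_{i+1})|\ge\kappa tM/K\qquad\text{and}\qquad h(S(\xi)\cap C_i)=o(tM).\]
\end{lem}

\begin{proof}
For $t\ge t_*$ use Lemma~\ref{lem:coarse}(b). Let $t\le t_*$. At level $i$, the direction of $y_0$ is that of some $y\in L$ with $|y|\le\sqrt2\la_1$. The coset $L+\xi$ is a union of translates of $\Gamma=L\cap y^\perp$, spaced $1/|y|$ apart. The lattice $\Gamma^*$ is the projection of $L$, and has minimal length at least $\la_1/\sqrt2$.

Consider the slice at height $uR$. If $1-u^2\ge\sqrt t$, then Lemma~\ref{lem:coarse}(a) applies to it. So its number of points is comparable to its volume divided by $|y|$, and a proper flat of the slice contains a fraction $o(1)$ of them. The remaining slices contain $O(\sqrt d\,t^{(d-1)/4}M)=o(tM)$ points in all.

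At the base of either cap we have $(1-u^2)^{d/2}\ge\kappa t/2$. The density of the height, divided by its tail, is $O((\sqrt d+du)/(1-u^2))$, and consecutive slices differ in $u$ by $O(\sqrt t/d)$. So a single slice of $C_i$ accounts for $o(tM)$ points. All claims follow by summing over slices.
\end{proof}

Finer counts need larger frequencies. For $s=t+i\tau$, let $\vartheta(s)$ be the left side of \eqref{eq:poisson} with $\Gamma=L$. Write $s=s'+2\pi ij$ with $j\in\Z$ and $|\operatorname{Im}s'|\le\pi$. As $Q$ is integral on $L$, up to a phase $\vartheta(s)$ is the sum \eqref{eq:poisson} at $(s',\eta-j\xi)$. Let $\vartheta^\natural(s)$ be the term for which $w$ is nearest to $\eta-j\xi$.

\begin{lem}\label{lem:theta}
Uniformly in $\xi,\eta\in\R^d$, we have $\int_{|\tau|\le6\pi}|\vartheta-\vartheta^\natural|\,\frac{d\tau}{|s|}\le e^{-cd}\,t\,(2\pi/t)^{d/2}$.
\end{lem}

\begin{proof}
We measure everything in units of $(2\pi/t)^{d/2}$. A pointwise error of $e^{-cd}t^2$ is acceptable. Put $u=4\pi^2t/|s'|^2$, so that the factor $(2\pi/s')^{d/2}$ has size $(tu/4\pi^2)^{d/4}\le1$. If $u\ge7.2$, the other terms have $|w-\eta+j\xi|\ge\la_1/2$. By \eqref{eq:L} they sum to $O(e^{-cud})$, which is acceptable. If $u<7.2$, then $tu/4\pi^2<0.183t<0.99$, so $\vartheta^\natural$ is itself acceptable. It remains to bound $\vartheta$ in this case.

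Let $z=is/2\pi$ and $y=\operatorname{Im}z<0.86$. The group $SL_2(\Z)$ permutes the functions $y^{d/4}|\vartheta|$ attached to the pairs $(\xi,\eta)$. Move $z$ to a point of height $Y=y/|pz+q|^2\ge\sqrt3/2$, with $p\ge0$ and $q$ coprime. By \eqref{eq:L}, $|\vartheta|\le C\max\{yY,\,y/Y\}^{d/4}$. Now $y/Y\le2y/\sqrt3<0.994$. Also $yY=y^2$ if $p=0$, and $yY\le tu/4\pi^2$ if $p=1$, and $yY\le y$ if $|pz+q|^2\ge y$. All these cases are acceptable. Otherwise $p\ge2$, $q=O(p)$ and $|z|\ge c/p$. The total contribution is then $O(\sum_{p\ge2}p^2\cdot y\,p^{-d/2})$, as required.
\end{proof}

If $\xi\in\frac12L$, then $Q(L+\xi)\subset Q(\xi)+\ell\Z$, where $\ell=1$ for $\xi\in L$ and $\ell=1/2$ otherwise. Extract a coefficient of $\vartheta$ by integrating over $|\tau|\le\pi/\ell$. For bounded $\eta$, the arcs $j=\pm1$ occur only when $\dist(\xi,L)\ge\la_1/2$, and are negligible. On the arc $j=0$, the term $\vartheta^\natural$ is the Laplace transform of the corresponding integrals over spheres. Hence for $n\in Q(\xi)+\ell\Z$ with $n\ge0$,
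\begin{equation}\label{eq:shell}
\sum_{x\in L+\xi,\ Q(x)=n}e(\eta\cdot x)\ =\ \ell\,m'(n)\,\iota_n(\eta)+O\big(e^{-cd}\,tMe^{t(n-k)}\big),
\end{equation}
where $\iota_n(\eta)$ is the mean of $e(\eta\cdot x)$ on the sphere $Q=n$.

Call $\xi\in\frac12L\setminus L$ \textbf{critical} if $Q(\xi)\in\frac12\Z$. Call $\xi\notin L$ \textbf{ordinary} if it is not critical. Put $v(t)=e^{-t/5}$ and $\gamma(t)=(t/4)/\sinh(t/4)$. For $0<t\le5.4$ we have
\begin{equation}\label{eq:v}
\begin{gathered}
A(t/2)+ct\le v(t)\le A(t/2.99)-ct,\qquad v(t)\le1-0.122t,\\
\gamma(t)+v(t)\le2v(t/2)-ct^2.
\end{gathered}
\end{equation}
Indeed, $e^{-s/2-s^2/24}\le A(s)\le e^{-s/2}$ and $v$ is convex. The last inequality follows from $1-\gamma(t)\ge t^2/(96+t^2)$ and $1-v(t/2)\le t/(10+t/2)$, since $v(t)=v(t/2)^2$.

\begin{prop}\label{prop:count}
At every level the following hold.
\begin{itemize}
\item[(a)] The ratio $|S(\xi)|/M$ is $A(t)+o(t)$ for $\xi=0$, and $A(t/2)+o(t)$ for critical $\xi$. For ordinary $\xi\in\frac12L$ it is $\gamma(t)+o(t^2)+O(e^{-cd}t)$.
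\item[(b)] For all $\xi$ it is at most $1+Ct$, and for ordinary $\xi$ it is at least $v(t)+ct$.
\end{itemize}
\end{prop}

\begin{proof}
For (a), sum the coefficient integrals over $n<k$ before estimating. The resulting kernel $1/(1-e^{-\ell s})$ is $O(1/|s|)$. So Lemma~\ref{lem:theta} gives $|S(\xi)|=\ell\sum_{n<k}m'(n)+O(e^{-cd}tM)$. This is a Riemann sum for $M$, at left endpoints in the first two cases and at midpoints in the third. Its error is an integral of $m''$, respectively $m'''$, against a bounded periodic kernel. Replacing $m'(k-u)$ by $tMe^{-tu}$ changes it by $o(tM)$, respectively $o(t^2M)$. Summing the geometric series gives (a).

For (b), bound $\mathbf 1_{Q<k}$ by $e^{-t(Q-k)}g_\pm(Q-k)$. Fourier inversion writes the sum of this function over $L+\xi$ as an integral of $\vartheta(s)e^{sk}$, with $\eta=0$, against a kernel that is $O(1/|s|)$. Replace $\vartheta$ by $\vartheta^\natural$. Up to $o(tM)$, the arc $j=0$ gives the integral of the same function over $\R^d$. As $e^{-tu}m'(k+u)\le(1+o(1))tM$, this is at most $(A(-t/\delta)+o(t))M$ for $g_+$ and at least $(A(t/\delta)-o(t))M$ for $g_-$. Taking $\delta=1/2$ gives the upper bound.

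For the lower bound take $\delta=2.99$. The arcs $j=\pm3$ are negligible. The arcs $j=\pm1,\pm2$ contribute $O(tM(e^{-c\dist(2\xi,L)^2/t}+e^{-cd}))$. By \eqref{eq:v} we are done, unless $\xi=\xi_0+\zeta$ with $\xi_0\in\frac12L$ and $\mu:=Q(\zeta)\le Ct$. If $\zeta=0$, use (a) and $\gamma(t)\ge1-t^2/96$. So let $\zeta\ne0$.

We have $Q(x+\zeta)=Q(x)+x\cdot\zeta+\mu$, so only the shells of $L+\xi_0$ with $|n-k|\le C\sqrt d$ can cross the boundary. By \eqref{eq:shell}, on each such shell $x\cdot\zeta+\mu$ is within Kolmogorov distance $o(1)$ of a variable $Y\sim N(\mu,2\mu/t)$. The truncation inequality for characteristic functions shows that $|x\cdot\zeta|>u\ge1$ holds for a fraction $O(u^{-2}+e^{-cd})$ of the shell. Together with (a), this gives
\[\frac{|S(\xi)|}M+o(t)\ \ge\ \ell t\sum_{n\in Q(\xi_0)+\ell\Z}e^{t(n-k)}\,\mathbb P(n+Y<k)\ =\ \sum_{\tau\in\frac{2\pi}\ell\Z}\pm\,t\,\frac{t\cos\mu\tau+\tau\sin\mu\tau}{t^2+\tau^2}\,e^{-\mu\tau^2/t}.\]
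The equality is Poisson summation. The term $\tau=0$ is $1$, and all signs are $+$ if $\ell=1$.

Each term has modulus at most $t^2/(t^2+\tau^2)$, because $(1+a)e^{-a}\le1$. So for $\ell=1/2$ the sum is at least $1-t^2/48$. For $\ell=1$, a term can be negative only if $\mu|\tau|>\pi/2$, and it is then at least $-(t/|\tau|)e^{-\pi|\tau|/2t}$. So the sum is at least $1+\frac t\pi\log(1-e^{-\pi^2/t})$. Both bounds exceed $1-0.113t$, and \eqref{eq:v} finishes the proof.
\end{proof}

We now fix $\kappa$ so small that at every level
\begin{equation}\label{eq:room}
|S(\xi)\setminus C_i|\ \ge\ (v(t)+ct)M\qquad\text{for ordinary }\xi.
\end{equation}

\section{The First Rule}\label{sec:first}

In this section we work at level $0$, where $t=5.4-o(1)$. Put $Z=|S(0)|$. Then
\[0.024M\le Z\le0.025M,\qquad v(t)\ge0.339,\qquad A(t/2)\le0.196,\qquad M\ge e^{0.57d}.\]
Fix an ordinary $\xi$, and put $S'=S(\xi)\setminus C_0$. Choose a prime $p$ with $0.89d\le Z/p\le0.9d$. Then $|S'|/p\ge12d$.

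Let $\varphi\colon L\to\mathbb F_p$ be a uniformly random homomorphism. It splits $\Sigma=S'$ into fibres $T_a=\{x\in\Sigma:\varphi(x-\xi)=a\}$, and likewise $\Sigma=S(0)$ into the fibres of $\varphi$. Let $S^+$ contain one vector from each pair $\pm x$ in $S(0)\setminus\{0\}$, and put $T^+=S^+\cap\ker\varphi$. A \textbf{statistic} bounded by $H$ is a function
\[F(T)\ =\ \sum_{j\le q}\ \sum_{x_1,\dots,x_j\in T\text{ distinct}}f_j(x_1,\dots,x_j),\qquad|f_j|\le H,\quad q=O(\log d).\]
Let $T^*$ be the Poisson process of intensity $1/p$ on the set in question.

\begin{lem}\label{lem:pseudo}
The average of $F(T_a)$ over $a$ has mean $\E F(T^*)+O(He^{-\sqrt d})$ and variance $O(H^2e^{-\sqrt d})$. Also $\E F(T^+)=\E F(T^*)+O(He^{-\sqrt d})$.
\end{lem}

\begin{proof}
To treat one or two random fibres, represent $x$ by $(x-\xi,e_1)$ or $(x-\xi,e_2)$ in $L\oplus\Z^2$, where $|\xi|\le R$ (and $\xi=0$ for $S(0)$). For $T^+$, represent $x$ by itself. A tuple then lies in the fibres when it lies in the kernel of a random homomorphism to $\mathbb F_p$. This has probability $p^{-r}$, where $r$ is its rank modulo $p$. The span of the tuple has index at most $d^{O(q)}<p$ in its saturation, so $r$ is the rank over $\mathbb Q$. Independent tuples thus contribute just as in the Poisson model, and we must bound the dependent ones.

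Call an independent tuple of at most $2q$ points good if its span is saturated, all $|x_i|^2\ge0.8R^2$, and $|x_i\cdot x_j|\le R^2/(200q)$ for $i\ne j$. By Lemma~\ref{lem:coarse}(b) and \eqref{eq:L}, the last two conditions fail for a fraction $e^{-cd/q^2}$ of the tuples. If the first fails, there is a linear relation modulo a prime $l\le d^{O(q)}$. A coset of $lL$ has at most $e^{\pi k/2}\Theta_L(2\pi)\le e^{-0.4d}M$ points in the ball. So this happens for a fraction $d^{O(q^2)}e^{-0.4d}$ of the tuples.

The rational span of a good tuple contains no further point of our set. Indeed, such a point is an integer combination $\sum c_ix_i$, of squared length at least $0.79R^2\sum c_i^2$. The span of any tuple contains at most $d^{O(q)}$ points. Since $|\Sigma|/p=O(d)$, the dependent tuples contribute at most $d^{O(q^2)}e^{-cd/q^2}$ times the bound on the summand.
\end{proof}

\begin{lem}\label{lem:base}
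There is a rule for $S(0)$ with $2p$ nodes whose corank on $S(0)$ and waste on $S'$ are at most $pd^{-10}$.
\end{lem}

\begin{proof}
Below, $\nu=\lceil C\log d\rceil$ with $C$ large enough at each step.

\emph{The fibres of $S(0)$.} Let $G$ be the Gram matrix of $T$, and put $F_0(T)=\tr(I-G/CR^2)^{2\nu}$. This is a polynomial statistic bounded by $d^{O(\nu)}$, and it is at least the nullity of $G$. Sum \eqref{eq:shell} over $n<k$, and take finite differences in $\eta$ with step $e^{-d^{2/3}}$. We find that the moments of degree $O(\nu)$ of the uniform measure on $S(0)$ agree, up to $e^{-\sqrt d}$, with those of a rotation invariant measure. The latter lives on $0.8R\le|x|\le R$, up to mass $e^{-cd}$.

Take a Poisson number, with mean at most $0.9d$, of such rotation invariant vectors. By the standard bounds for the singular values of Gaussian matrices \cite{ver}, the spectrum of $G$ lies in $[cR^2,CR^2]$ with probability $1-e^{-cd}$. Hence $\E F_0(T^*)\le d^{-12}$. The same holds for $S^+$, because $F_0$ is even in each point.

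By Lemma~\ref{lem:pseudo} and Markov's inequality, the following hold with probability at least $1/2$. The average of $F_0(T_a)$ is at most $d^{-10}$, we have $F_0(T^+)\le d^{-10}$, and $|T^+|<d$. The Gram matrix of $T^+$ is then at least $cR^2I$. So there is a vector $s$ with $1\le|s|\le C$ and $s\cdot x=1/2$ for all $x\in T^+$. Let $\Lambda=\ker\varphi$ and
\[X\ =\ (\Lambda^*/L)\ \cup\ (s+\Lambda^*/L),\]
with equal weights. This is a rule for $S(0)$, of corank at most $\sum_aF_0(T_a)\le pd^{-10}$.

\emph{The fibres of $S'$.} Put $u_s(x)=(1,x,e(s\cdot x),e(s\cdot x)x)\in\C^{2d+2}$ and
\[F_s(T)\ =\ \tr\Big(I-\frac1{Cd}\sum_{x\in T}u_s(x)u_s(x)^*\Big)^{2\nu}.\]
The waste of $X$ on $S'$ is at most $\sum_aF_s(T_a)$. We first show that $\E F_s(T^*)\le d^{-12}$ whenever $1\le|s|\le C$.

For a unit vector $w$, the product $\langle w,u_s(x)\rangle$ is a nonzero analytic function of at most five linear forms in $x$, taken from a compact family. By Lemma~\ref{lem:coarse}(b) it is subgaussian for $x$ uniform in $S'$. A net argument thus bounds the largest eigenvalue of $\sum u_su_s^*$ by $Cd$, with probability $1-e^{-cd}$. The same lemma shows that for each $\ep>0$ there is a $\delta>0$ such that every set $B_w=\{x:|\langle w,u_s(x)\rangle|<\delta\}$ has probability at most $\ep$.

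Take $N=11d$ independent points, and $N/\ep$ further ones as in \cite{vc}. If some $B_w$ contains $0.9N$ of the former, then with probability at least $1/2$ it contains at most $3N$ points in all. By Warren's bound on sign patterns \cite{war}, the sets $B_w$ cut out at most $(C/\ep)^{4d+4}$ subsets of the whole sample. Permuting the sample at random, we see that such a $w$ exists with probability at most $2(C/\ep)^{4d+4}2^N(3\ep)^{0.9N}$. For a small constant $\ep$ this is at most $e^{-d}$. So the least eigenvalue is at least $cd$ with probability $1-e^{-cd}$. This proves the bound on $\E F_s(T^*)$.

Since $s$ depends on $\varphi$, we need Lemma~\ref{lem:pseudo} uniformly in $s$. The statistic $F_s$ depends on $s$ only through factors $e(s\cdot z)$, where $z$ is a signed sum of $O(\nu)$ points of $T$. Replace each by its Taylor polynomial in $s$ of degree $b=\lceil\log^4d\rceil$. The coefficients are $e^{O(\log^5d)}$ statistics, each bounded by $e^{O(\log^5d)}$. By Chebyshev's inequality, with probability $1-o(1)$ all their averages over $a$ are within $e^{-\sqrt d/4}$ of their Poisson means.

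The remainder is at most $d^{O(\nu)}(C\nu)^b|T|^{2\nu}\sum_{x\in T}|s\cdot x|^b/b!$. Apply Cauchy--Schwarz, the subgaussian bound, and Lemma~\ref{lem:pseudo} for powers of $|T|$. The remainder then has average at most $d^{O(\nu)}(C\nu/\sqrt b)^b\le d^{-20}$, both over $a$ and in the Poisson model. So with probability $1-o(1)$ we have $\sum_aF_s(T_a)\le pd^{-10}$ for all $s$ in question.
\end{proof}

\begin{prop}\label{prop:first}
There is a regular rule for $S(0)$ with at most $0.12M/(d+1)$ nodes that is independent on $S(\xi)\setminus C_0$ for every ordinary $\xi$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:coarse}, $h(S')=o(M)$. Lemmas~\ref{lem:greedy} and~\ref{lem:complete} make the rule of Lemma~\ref{lem:base} regular, at the cost of $2pd^{-10}$ nodes and no further waste.

No $S(\xi)$ is empty, so $L$ has covering radius at most $R$ and contains $d$ independent vectors of length at most $2R$. In the coordinates they define, a minor of the jet matrix is, in each node, a unit times a polynomial of degree at most $d^4$. So Lemma~\ref{lem:recycle} applies with $r=d^4$. It gives a regular rule with $(2+o(1))p$ nodes that is independent on $S'$.

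Up to translation, only finitely many sets $S'$ occur as $\xi$ varies. Apply Lemma~\ref{lem:connect}, and note that $4(d+1)p\le0.113M$.
\end{proof}

\section{Refining the Lattice}\label{sec:refine}

In this section we prove Theorem~\ref{thm:main}(b).

\begin{prop}\label{prop:tower}
At each level $i$ there is a regular rule $X_i$ for $S_i(0)$, with $\lfloor v(t)M/(d+1)\rfloor$ nodes, such that
\begin{itemize}
\item[(I)] $X_i$ is independent on $S_i(\xi)\setminus C_i$ for ordinary $\xi$;
\item[(II)] its corank on $S_i(\xi)$ is at most $tM/d^2$ for critical $\xi\notin L_{i+1}$;
\item[(III)] its corank on $S_i(\xi)$ is $o(tM/d)$ for $\xi\in L_{i+1}\setminus L_i$.
\end{itemize}
\end{prop}

\begin{proof}
Each step in Lemma~\ref{lem:greedy} removes at least $d-6$ points, until the remaining set lies in a flat of codimension $8$. By Lemma~\ref{lem:coarse}(a), such a flat contains $O(t^4M/d^4)$ points.

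For $i=0$, add general nodes to the rule of Proposition~\ref{prop:first}. Then (I) follows from \eqref{eq:room}. The added nodes supply more than $0.21M$ rows, and a critical $S(\xi)$ has fewer than $0.2M$ points. So they alone give (II) and (III).

Now assume that $X_i$ is given. Let $t=t_i$, and let $M'=2^{d/2}M$ be the volume at level $i+1$. Lift $X_i$, and add a list $Y$ of $m$ nodes to reach the required number. Then
\[(d+1)m\ =\ \big(v(t/2)-v(t)+O(e^{-cd}t)\big)M'.\]
Each $S_{i+1}(\xi)$ is a union of $2^{d/2}$ sets $S_i(\xi')$, which we call its parts. Order the points by a small perturbation of $y_0$, so that the caps come last.

\emph{The greedy process.} Run Lemma~\ref{lem:greedy} on $S_{i+1}(\xi)$ or on $S_{i+1}(\xi)\setminus C_{i+1}$. Suppose that at least half of the parts are ordinary and the others are as in (II). Then $|E_0|\le CtM'$. We claim that each step removes $d+1$ points until only $o(tM')$ remain. For $t\ge t_*$ this follows from Lemma~\ref{lem:coarse}(a).

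Let $t<t_*$. By (I), $E_0$ contains all the points of the ordinary parts in $C_i\setminus C_{i+1}$. By Lemma~\ref{lem:cap}, it therefore has at least $ctM'$ points in $C_i$, of which a hyperplane contains $o(tM')$. As long as the remaining points outside $C_i$ are not in a flat of codimension $2$, a step removes at most one point of $C_i$. There are only $O(tM'/d)$ such steps, so all of them remove $d+1$ points. After that, $O(tM'/d)$ points remain outside $C_i$. The steps continue to remove $d+1$ points until those left in $C_i$ lie in a hyperplane. This proves the claim. Each later step falls short by at most $7$, until a flat of codimension $8$ is reached. Hence
\begin{equation}\label{eq:left}
|E_m|\ \le\ \max\big\{O(t^4M'/d^4),\ |E_0|-(d+1)m+o(tM'/d)\big\}.
\end{equation}

\emph{The three conditions.} If $\xi\notin L_{i+2}$, all parts are ordinary. If $\xi$ is ordinary at level $i+1$, then \eqref{eq:room} at that level leaves $ctM'$ points to spare, and the claim gives (I). If $\xi$ is critical at level $i+1$, then
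\[|E_0|-(d+1)m\ =\ \big(A(t/4)-v(t/2)+o(t)\big)M'\ \le\ -ctM',\]
and \eqref{eq:left} gives (II).

Let $\xi\in L_{i+2}\setminus L_{i+1}$, and use the coordinates of level $i$. All parts come from $\frac12L\setminus L_{i+1}$. For $x\in L_{i+1}$ we have $Q(\xi+x)\equiv Q(\xi)+\xi\cdot x$ modulo $\frac12$. The character $x\mapsto\xi\cdot x$ modulo $\frac12$ is nontrivial, since $L_{i+1}^*=2L_{i+1}$. So exactly half of the parts are critical. By (I), (II) and Proposition~\ref{prop:count}(a),
\[|E_0|\ \le\ \Big(\frac{\gamma(t)-v(t)}2+o(t^2)+O(t/d^2)\Big)M'.\]
By the last inequality in \eqref{eq:v}, this is at most $(d+1)m+O(tM'/d^2)$, and \eqref{eq:left} gives (III). The hypothesis (III) has not been used so far, so the $o(\cdot)$ term does not grow with $i$.

\emph{Regularity.} The lift of $X_i$ is a rule for $S_{i+1}(0)$. By regularity and (III) at level $i$, its corank is $o(tM'/d)$, whereas $m\ge ctM'/d$. So Lemma~\ref{lem:complete} applies. Conditions (I)--(III) at level $i+1$ amount to finitely many lower bounds on ranks. They hold for a general $Y$ in the open set of that lemma, and they survive a small perturbation of the lifted rule.
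\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Return to the original coordinates. Let $R_0=\sqrt{2k_0}$, and let $r_i\to0$ be the covering radius of $L_i$. View $X_i$ as an $L_i^*$-periodic measure $\mu_i$ of mean one. It has at most $\vol(B^d)R_0^d/(d+1)$ atoms per unit volume.

Let $h$ be a Schwartz function whose frequencies $\la$ satisfy $|\la|<R_0-r_i$. Then $\int h\,d\mu_i=\int h\,dx$. Suppose that $h$ vanishes doubly on $\supp\mu_i$. For $|\xi|\le r_i$, Poisson summation shows that $\sum_{\la\in L_i}\hat h(\la+\xi)e(\la\cdot x)$ does so too. This function has spectrum in $S_i(0)$, so it is zero by regularity. Hence $h=0$.

After a dilation, $\mu_i$ is therefore regular up to $1+2\ep$, with at most $\beta_d(1+2\ep)^d(1-r_i/R_0)^{-d}$ atoms per unit volume. Apply Proposition~\ref{prop:transfer}, and let $i\to\infty$ and $\ep\to0$.
\end{proof}

\section{Other Dimensions and Equal Weights}\label{sec:other}

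Divisibility by $16$ is used only to obtain the lattice $L$ and the chain $L_i$. The size of $d$ matters throughout Sections~\ref{sec:count}--\ref{sec:refine}. Theorem~\ref{thm:main}(a) suggests that neither restriction is needed.

\begin{problem}
Does Theorem~\ref{thm:main}(b) hold for every $d\ge2$?
\end{problem}

By Proposition~\ref{prop:transfer}, it would be enough to find periodic measures on $\R^d$ that are regular up to $1$ and have arbitrarily close to $\beta_d$ atoms per unit volume. For equal weights the parameter count is $D_n/d$, which on $S^2$ is the conjecture of Hardin and Sloane \cite{hs}. Our method says nothing about it, since both the partition of unity and Lemma~\ref{lem:complete} need small weights.

\end{document}
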